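\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cT{\mathcal T}\def\bA{\mathbf A}\def\ii{\mathrm i}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Pic}{Pic}
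\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Jac}{Jac}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Tensor Products of Stability Conditions]{Tensor Products of Stability Conditions: Phase Gaps and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether two Bridgeland stability conditions always have a tensor product. Following the passage from finite hearts to moduli spaces in \cite{LQW}, we show that the product exists and is unique as soon as the phases of one factor are not dense. In general it does not exist. Hirzebruch's ball quotient $\Sigma$ carries a standard stability condition, with central charge $Z$, such that no numerical stability condition on $\Sigma\times\Sigma$ has central charge $Z(A)Z(B)$ on all exterior products $A\boxtimes B$.
\end{abstract}

\maketitle
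\tableofcontents
\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

\section{Introduction}
A stability condition in the sense of Bridgeland \cite{B1} is a categorical counterpart of a holomorphic volume form, with semistable objects in the role of special Lagrangians. Volume forms can be multiplied, and a product of special Lagrangians is special. This has led to the folklore expectation that any two stability conditions $\sigma$ on $\cD$ and $\tau$ on $\cE$ have a \emph{product}. By this we mean a stability condition $\rho$ on $\cD\otimes\cE$ such that
\begin{itemize}
\item[(P1)] $Z_\rho(A\boxtimes B)=Z_\sigma(A)Z_\tau(B)$ for all $A\in\cD$ and $B\in\cE$;
\item[(P2)] $\cP_\sigma(\phi)\boxtimes\cP_\tau(\psi)\subset\cP_\rho(\phi+\psi)$ for all $\phi,\psi\in\RR$.
\end{itemize}

The closest earlier result is due to Liu \cite{Liu}. He constructs stability conditions on $X\times C$, for a curve $C$, from stability conditions on $X$; see also \cite{LMPSZ}. Fan \cite{Fan} constructs products on $(\PP^1)^n$ in a range where every stable object is an exterior product. Haiden-Katzarkov-Simpson \cite{HKS} study the case where $\cD$ is the Fukaya category of a surface, and work out $A_5\otimes A_2$. The Gepner stability conditions of \cite{ALT} are also related, since Fermat polynomials are Thom-Sebastiani sums. To our knowledge, the general question has remained open.

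In this paper, we construct the product whenever the phases of one factor have a gap, and we show that the answer in general is negative.

\subsection{Finite hearts and products}
Lu-Qiu-Wu (=LQW) \cite{LQW}, building on \cite{BS,HKK}, identify the principal component of the stability space of a graded skew-gentle algebra with a moduli space of quadratic differentials. After a rotation, a differential gives an S-graph, whose edges are the simple objects of a finite heart. The comparison map is defined on the chambers of these hearts, and is then extended with the help of the $\CC$-action.

We use the same strategy for products. We rotate $\sigma$ until its heart has finite length, and we label its simple objects by objects of $\cE$. If all simple objects have the same phase, the product can be written down directly. One quadratic inequality carries it through the chamber, and a uniqueness statement glues the chambers. All that is needed is that $\sigma$ \emph{has a gap}, meaning that the phases of its semistable objects are not dense in $\RR$.

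\begin{theorem}[Theorem \ref{thm:gap}]\label{thm:A}
Let $\cD$ and $\cE$ be Hom-finite pretriangulated dg categories over $\CC$. If $\sigma$ has a gap and $\tau$ is arbitrary, then they have a unique product $\sigma\boxtimes\tau$. It depends holomorphically on $(\sigma,\tau)$.
\end{theorem}

This covers every generic-finite component, in particular those of \cite{LQW}.

\subsection{Algebraic surfaces without products}
Our main result is that the gap cannot be dropped. The product already fails for the standard stability conditions on a smooth projective surface, and it fails even if (P2) is not required.

Let $\Sigma$ be Hirzebruch's ball quotient with $K_\Sigma^2=5625$ and $\chi(\cO_\Sigma)=625$, cf. \cite{Hir}. For $t>0$, let $\sigma_t$ be the stability condition of \cite{B2,AB} on $\cD^b(\Sigma)$ with central charge $-\int_\Sigma e^{-\ii tK_\Sigma}\ch(-)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:B}
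For all sufficiently small $t>0$, no numerical stability condition on $\cD^b(\Sigma\times\Sigma)$ satisfies {\rm (P1)} for the pair $(\sigma_t,\sigma_t)$.
\end{theorem}

Exterior products do not span the numerical Grothendieck group of $\Sigma\times\Sigma$, and the theorem excludes every extension of the central charge to that group. The variety $\Sigma\times\Sigma$ does carry stability conditions, by Li's theorem \cite{Li}.

The proof again starts by identifying a heart. Along certain surfaces in $\Sigma\times\Sigma$, including the diagonal, the heart of any numerical stability condition is a tilt of coherent sheaves. This bounds the volume from below in terms of the signature $K_\Sigma^2-8\chi(\cO_\Sigma)$, which is positive.

Several ingredients are borrowed. The use of $\Pic^0$-invariance to confine supports comes from Fu-Li-Zhao \cite{FLZ}. The analysis of the tilt follows \cite[Lemma 10.1]{B2} and \cite{BM}. Testing an exterior product on the diagonal was suggested by the nef classes with negative intersection in \cite{DELV}. The number $K^2-8\chi$ also appears when Bogomolov's inequality is applied to Ulrich bundles, cf. \cite{Bea}.

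The same argument bears on the prediction of \cite[\S 2.1]{BMT} that $-\int e^{-\beta-\ii\omega}\ch(-)$ is the central charge of a stability condition for every ample $\omega$. Contractible divisors are known to obstruct the double tilt proposed there \cite{Sch,MaS}. In Corollary \ref{cor:BMT} we obtain a threefold on which they obstruct every heart.

\subsection{Contents}
The sections are as follows:
\begin{itemize}
\item Section \ref{sec:pre}: we fix conventions and state the results that we quote.
\item Section \ref{sec:gap}: we construct products from hearts of finite length.
\item Section \ref{sec:tilt}: we describe hearts along contracted surfaces and deduce inequalities for central charges.
\item Section \ref{sec:counter}: we apply these inequalities to $\Sigma\times\Sigma$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
\subsection{Stability conditions}
We work over $\CC$. Let $\cD$ be a triangulated category with a surjection $K(\cD)\to\Lambda$ onto a lattice of finite rank. Fix a Euclidean norm on $\Lambda_\RR$, and write $\|A\|$ for the norm of the class of $A$.

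Every stability condition $\sigma=(Z,\cP)$ is assumed to satisfy the \emph{support property} for some such $\Lambda$. That is, $Z$ factors through $\Lambda$, and $\|A\|\le C|Z(A)|$ for a constant $C$ and all semistable $A$. These stability conditions form a complex manifold $\Stab_\Lambda(\cD)$ with a $\CC$-action, and $\sigma\mapsto Z$ is a local isomorphism to $\Hom(\Lambda,\CC)$. Each $\cP(\phi)$ is abelian of finite length. The \emph{stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan (=HN) factors.

The distance between two slicings is
\[
d(\cP,\cP')=\inf\{\epsilon\ge0\mid\cP'(\phi)\subset\cP([\phi-\epsilon,\phi+\epsilon])\text{ for all }\phi\}.
\]
Two stability conditions with the same central charge and distance less than $1$ are equal \cite[Lemmas 6.1 and 6.4]{B1}.

\begin{theorem}[{\cite[Proposition A.5]{BMS}, \cite[Theorem 1.2]{Bay}}]\label{thm:deform}
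Let $\rho_0\in\Stab_\Lambda(\cD)$, and let $Z_t$, $t\in[0,1]$, be a path in $\Hom(\Lambda,\CC)$ starting at its central charge. Let $Q$ be a quadratic form on $\Lambda_\RR$ which is non-negative on $\rho_0$-semistable objects and negative definite on each $\ker Z_t$. Then $Z_t$ lifts uniquely to a path $\rho_t$ in $\Stab_\Lambda(\cD)$ starting at $\rho_0$, and $Q\ge0$ on all $\rho_t$-semistable objects.
\end{theorem}

\subsection{Tensor products}
We do not distinguish a pretriangulated dg category from its homotopy category. For two such categories, $\cD\otimes\cE$ is the idempotent completion of the pretriangulated hull of their dg tensor product. The functor $\boxtimes$ is exact in each variable, and
\begin{equation}\label{eq:kunneth}
\Hom^k(A\boxtimes B,A'\boxtimes B')=\bigoplus_{p+q=k}\Hom^p(A,A')\otimes\Hom^q(B,B').
\end{equation}
For smooth projective varieties we have $\cD^b(X)\otimes\cD^b(Y)=\cD^b(X\times Y)$.

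\subsection{Numerical stability conditions}
Let $X$ be a connected smooth projective variety. A stability condition on $\cD^b(X)$ is \emph{numerical} if its lattice is a quotient of the numerical Grothendieck group. Its central charge is then of the form
\begin{equation}\label{eq:u}
Z=-\int_Xu\cdot\ch(-),\qquad u\in N^*(X)_\CC,
\end{equation}
where $N^*(X)$ is the ring of algebraic cycles modulo numerical equivalence.

If $X$ is a surface, then $u=e^{-\beta-\ii\omega}$ occurs for all $\beta,\omega\in\NS(X)_\RR$ with $\omega$ ample. The support property then holds on the full numerical Grothendieck group, cf. \cite{AB} and \cite[Theorem 6.10]{MS}.

\begin{theorem}\label{thm:quoted}
Let $(Z,\cP)$ be a numerical stability condition on $\cD^b(X)$.
\begin{enumerate}
\item {\rm(\cite[Theorem 3.5.1]{Pol})} Tensoring with any $P\in\Pic^0(X)$ preserves each $\cP(\phi)$.
\item {\rm(\cite[Theorem 1.1]{FLZ})} If the Albanese morphism of $X$ is finite, then all skyscraper sheaves $\cO_x$ are stable of the same phase.
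\end{enumerate}
\end{theorem}

\section{Products from hearts of finite length}\label{sec:gap}
In this section, $\cD$ and $\cE$ are Hom-finite, with lattices $\Lambda_1$ and $\Lambda_2$. We put $\Lambda=\Lambda_1\otimes\Lambda_2$, with the tensor product norm. The stability conditions with a gap form an open $\CC$-invariant subset $\Stab^{\rm gap}_{\Lambda_1}(\cD)$ of $\Stab_{\Lambda_1}(\cD)$.

\begin{theorem}\label{thm:gap}
Any $\sigma\in\Stab^{\rm gap}_{\Lambda_1}(\cD)$ and $\tau\in\Stab_{\Lambda_2}(\cE)$ have a unique product. This defines a holomorphic map
\[
\boxtimes:\Stab^{\rm gap}_{\Lambda_1}(\cD)\times\Stab_{\Lambda_2}(\cE)\to\Stab_\Lambda(\cD\otimes\cE).
\]
\end{theorem}

The proof occupies the rest of the section. If $\rho$ is a product of $\sigma$ and $\tau$, and $\lambda\in\CC$, then $\lambda\cdot\rho$ is a product of $\lambda\cdot\sigma$ and $\tau$. So we may assume that
\[
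\cH:=\cP_\sigma((0,1])=\cP_\sigma([\tfrac12-\delta,\tfrac12+\delta])\quad\text{for some }\delta<\tfrac12 .
\]
By the support property, $\Im Z_\sigma$ is bounded below by a positive constant on nonzero objects of $\cH$. Hence $\cH$ has finite length. Let $\Sim\cH$ be a set of representatives of its simple objects. They are stable and have endomorphism ring $\CC$.

Define homomorphisms $\Lambda\to\CC$ by
\[
R=(\Re Z_\sigma)\otimes Z_\tau,\qquad J=(\Im Z_\sigma)\otimes Z_\tau,\qquad Z_t=tR+\ii J\quad(0\le t\le1).
\]
Thus $Z_1=Z_\sigma\otimes Z_\tau$. The support properties of $\sigma$ and $\tau$ give $c>0$ with
\begin{equation}\label{eq:boxsupport}
\Im Z_\sigma(S)\cdot|Z_\tau(B)|\ge c\,\|S\|\,\|B\|
\end{equation}
for all $S\in\Sim\cH$ and all $\tau$-semistable $B$.

\subsection{Box filtrations}
A \emph{box filtration} of $V\in\cD\otimes\cE$ is a sequence $0=V_0\to\dots\to V_m=V$ whose successive cones are $S_k\boxtimes B_k$, with $S_k\in\Sim\cH$ and $B_k\in\cE$. We call the $B_k$ its \emph{labels}, and allow them to be zero. Its \emph{class} is $\sum_k[S_k]\otimes[B_k]\in K(\cD)\otimes K(\cE)$.

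The objects with a box filtration form the triangulated subcategory $\cT$ generated by all exterior products. For an interval $I$, let $\cT(I)$ consist of the objects having a box filtration with labels in $\cP_\tau(I)$. By \eqref{eq:kunneth},
\begin{equation}\label{eq:vanish}
\Hom(\cT(I),\cT(I'))=0\quad\text{if }\phi>\phi'\text{ for all }\phi\in I,\ \phi'\in I'.
\end{equation}

\begin{lemma}\label{lem:sort}
Let $\theta\in\RR$. A box filtration of $V$ with labels in $\cP_\tau(I)$ can be replaced by one of the same class whose first labels lie in $\cP_\tau(I\cap(\theta,\infty))$ and whose remaining labels lie in $\cP_\tau(I\cap(-\infty,\theta])$.
\end{lemma}
\begin{proof}
Call labels of the two kinds high and low. Truncating each label at $\theta$, we may assume that every label is of one kind.

Suppose that a low factor $S'\boxtimes B'$ is directly followed by a high factor $S\boxtimes B$. Since $\Hom^{<0}(S,S')=0$ and $\Hom^{\le0}(B,B')=0$, their extension is classified by an element of
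\[
\Hom^1(S\boxtimes B,S'\boxtimes B')=\Hom(S,S')\otimes\Hom^1(B,B').
\]
If $S\ne S'$, the extension splits and we exchange the two factors. If $S=S'$, the extension is $S\boxtimes B''$, where $B''\in\cP_\tau(I)$ is an extension of $B$ by $B'$. We then truncate $B''$ at $\theta$.

In both cases, the octahedral axiom replaces the pair by a high factor followed by a low one, without changing the class. The number of pairs in the wrong order drops by one, so the process stops.
\end{proof}

\begin{lemma}\label{lem:class}
We have $\cT=\cD\otimes\cE$. The class of a box filtration of $V$ depends only on $V$, and defines a homomorphism $K(\cD\otimes\cE)\to K(\cD)\otimes K(\cE)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:sort} at finitely many integers. This sorts any box filtration into blocks lying in $\cT((p,p+1])=\cT((0,1])[p]$, with $p$ decreasing. By \eqref{eq:vanish} and \cite[Lemma 3.2]{B1}, $\cT((0,1])$ is the heart of a bounded t-structure on $\cT$. A triangulated category with a bounded t-structure is idempotent complete \cite{LC}, so $\cT=\cD\otimes\cE$.

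Classes add under concatenation and change sign under the shift. Two box filtrations of $V$ therefore give a box filtration of the cone of $\mathrm{id}_V$, whose class is the difference of theirs. So it suffices to treat $V=0$. After sorting, the blocks are the shifted cohomology objects of $0$, and hence vanish. An iterated extension in a heart vanishes only if all its factors do. Thus all labels are zero.
\end{proof}

\subsection{The initial stability condition}
By Lemma \ref{lem:class}, objects of $\cD\otimes\cE$ have classes in $\Lambda$. Consider the quadratic form
\[
\Delta=\Im(R\cdot\overline J)\quad\text{on }\Lambda_\RR .
\]

\begin{proposition}\label{prop:initial}
Put $\cP_0(\phi+\frac12)=\cT(\{\phi\})$. Then $\rho_0=(Z_0,\cP_0)$ lies in $\Stab_\Lambda(\cD\otimes\cE)$. Its semistable objects satisfy $c\|V\|\le|J(V)|$ and $\Delta(V)=0$.
\end{proposition}
\begin{proof}
Let $0\neq V\in\cT(\{\phi\})$. Each nonzero factor contributes a positive multiple of $e^{\ii\pi\phi}$ to $J(V)$, and a real multiple of it to $R(V)$. Hence $Z_0(V)$ has the required phase and $\Delta(V)=0$. Also $c\|V\|\le|J(V)|$ by \eqref{eq:boxsupport}. The Hom-vanishing is \eqref{eq:vanish}.

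It remains to find HN filtrations. By Lemma \ref{lem:sort}, we may assume that $V\in\cT(I)$ with $I$ of length $\frac12$. Choose an $\RR$-linear form $\ell$ on $\CC$ with $\ell(e^{\ii\pi\phi})\ge1$ for $\phi\in I$. Every box filtration of $V$ with nonzero semistable labels in $\cP_\tau(I)$ satisfies
\[
c\sum_k\|S_k\|\,\|B_k\|\le\ell(J(V)).
\]
So the labels of all such filtrations have only finitely many classes, and their phases lie in one finite set $\Theta\subset I$.

Now apply Lemma \ref{lem:sort} at each point of $\Theta$, refine the labels by their HN filtrations, and discard zero factors. Each resulting block involves a single phase, so the blocks form an HN filtration of $V$.
\end{proof}

\subsection{Deformation through the chamber}
\begin{proposition}\label{prop:path}
The path $Z_t$ lifts to a path $\rho_t=(Z_t,\cP_t)$ starting at $\rho_0$. All $\rho_t$-semistable objects satisfy $\Delta\ge0$.
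\end{proposition}
\begin{proof}
For $m\ge1$, put $Q_m(v)=|J(v)|^2+m\Delta(v)-c^2\|v\|^2$. This form is non-negative on $\rho_0$-semistable objects.

On $\ker Z_0$ we have $J=\Delta=0$. On $\ker Z_t$ with $0<t\le1$ we have $R=-\ii J/t$, so $\Delta=-|J|^2/t\le-|J|^2$. In both cases $Q_m(v)\le-c^2\|v\|^2$.

Theorem \ref{thm:deform} gives a lift, which is independent of $m$ by uniqueness. Letting $m\to\infty$ gives $\Delta\ge0$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $V\in\cP_s(\phi)$. For $t$ close to $s$, the $\rho_t$-HN factors of $V$ lie in $\cP_s(\phi)$.
\end{lemma}
\begin{proof}
Suppose that $d(\cP_s,\cP_t)<\epsilon<\frac18$. Decompose the $\rho_t$-HN factors of $V$ further into their $\rho_s$-HN factors. The resulting objects have phases within $2\epsilon$ of $\phi$, and their charges add up to $Z_s(V)$. So each of them satisfies $|Z_s|\le\sqrt2\,|Z_s(V)|$.

By the support property, their classes lie in a finite set independent of $t$. For small $\epsilon$, all their phases must therefore equal $\phi$.
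\end{proof}

\begin{lemma}\label{lem:persist}
If $\Delta(V)=0$ and $V$ is $\rho_t$-semistable for one $t\in(0,1]$, then it is so for all $t\in(0,1]$.
\end{lemma}
\begin{proof}
Semistability is a closed condition, so we only need openness. Let $V\in\cP_s(\phi)$ with $s>0$. Put $Z'=sR-\ii J$, so that
\[
|Z_s|^2-|Z'|^2=4s\Delta .
\]
For $t$ near $s$, the $\rho_t$-HN factors $U_k$ of $V$ lie in $\cP_s(\phi)$. By Proposition \ref{prop:path},
\[
|Z_s(V)|=|Z'(V)|\le\sum_k|Z'(U_k)|\le\sum_k|Z_s(U_k)|=|Z_s(V)|.
\]
Equality holds throughout, so each pair $(Z_s,Z')(U_k)$ is a positive multiple of $(Z_s,Z')(V)$. Since $s>0$, the same holds for $(R,J)$, and hence for $Z_t$. The $\rho_t$-phases of the $U_k$ are close to $\phi$, so they are all equal. Thus there is only one factor.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
We claim that $\rho_1$ is a product. Property (P1) is clear. For (P2), it suffices to consider $V=A\boxtimes B$, with $A\in\cH$ semistable and $B$ stable of phase $\psi$.

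The functor $-\boxtimes B:\cH\to\cP_0(\psi+\frac12)$ is exact, and it is fully faithful by \eqref{eq:kunneth}. It sends a simple object $S$ to a simple object. Indeed, a nonzero subobject of $S\boxtimes B$ contains some $S'\boxtimes B'$ with $B'$ stable of phase $\psi$. Any nonzero map $S'\boxtimes B'\to S\boxtimes B$ is invertible by \eqref{eq:kunneth}. By induction on the length of $A$, every subobject of $V$ is therefore $A'\boxtimes B$ with $A'\subset A$.

By Lemma \ref{lem:local}, the first $\rho_t$-HN factor of $V$ has this form for small $t>0$. We have
\[
Z_t(A'\boxtimes B)=\bigl(t\Re Z_\sigma(A')+\ii\Im Z_\sigma(A')\bigr)Z_\tau(B).
\]
Rescaling real parts preserves the order of arguments in the upper half plane. As $A$ is semistable, $A'\boxtimes B$ cannot destabilize $V$. So $V$ is $\rho_t$-semistable for small $t>0$. Since $\Delta(V)=0$, Lemma \ref{lem:persist} extends this to all $t\le1$. By continuity, the phase of $V$ at $t=1$ is $\phi_\sigma(A)+\psi$.

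Next, let $\rho$ be any product. Its central charge is determined by (P1), since exterior products span $K(\cD\otimes\cE)$ by Lemma \ref{lem:class}. Applying (P2) to the simple objects of $\cH$ gives
\begin{equation}\label{eq:near}
d(\cP_\rho,\cP_0)\le\delta<\tfrac12 .
\end{equation}
Two products are thus at distance less than $1$, and so they coincide.

Finally, let $(\sigma',\tau')$ be close to $(\sigma,\tau)$. Then $\sigma'$ has the heart $\cH$, with a constant $\delta'<\frac12$. The corresponding initial slicing $\cP_0'$ satisfies $d(\cP_0,\cP_0')\le d(\cP_\tau,\cP_{\tau'})$. Let $\rho'$ be the small deformation of $\sigma\boxtimes\tau$ with central charge $Z_{\sigma'}\otimes Z_{\tau'}$. By \eqref{eq:near}, its distance from $\sigma'\boxtimes\tau'$ is less than $1$, so the two are equal. Hence $\boxtimes$ is continuous. It is bilinear in local coordinates, and so holomorphic. \qed

\begin{remark}
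If $\cH$ is a finite heart and $Z$ sends its simple objects to the open upper half plane, then $(\cH,Z)$ has a gap. So every generic-finite component lies in $\Stab^{\rm gap}$. By \cite[Theorem 1.2]{LQW}, Theorem \ref{thm:gap} applies to all the stability conditions of graded skew-gentle algebras constructed there from quadratic differentials. By uniqueness, the product does not depend on the S-graph used to build it.
\end{remark}

\section{Hearts along contracted surfaces}\label{sec:tilt}
In this section, $X$ is a connected smooth projective variety of dimension $n$ with finite Albanese morphism, and $(Z,\cP)$ is a numerical stability condition on it. By Theorem \ref{thm:quoted}(2) and the $\CC$-action, we may assume that it is \emph{normalized}: all $\cO_x$ are stable of phase $1$, and $Z(\cO_x)=-1$. The symbols $\cD^{\le0}$, $\cD^{\ge0}$ and $H^i$ refer to the standard t-structure.

\subsection{Stable factors}
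\begin{lemma}[cf. \cite{FLZ}]\label{lem:support}
Let $f:X\to\bA$ be a morphism to an abelian variety. Let $G$ be an object with $G\otimes f^*P\cong G$ for all $P\in\Pic^0(\bA)$. Then every stable factor of $G$ is supported on finitely many fibres of $f$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:quoted}(1), $\Pic^0(\bA)$ permutes the finitely many isomorphism classes of stable factors of $G$. The group is divisible, so it fixes each of them. Hence it also fixes each cohomology sheaf $M$ of a stable factor.

Suppose that the support of $M$ contains an irreducible curve not contracted by $f$, with normalization $\nu:C\to X$. The torsion-free quotient of $\nu^*M$ is a bundle of some rank $r>0$, invariant under all $\nu^*f^*P$. Taking determinants, we see that the image of $\Pic^0(\bA)\to\Pic^0(C)$ is killed by $r$. So this map is zero, which is impossible because $f\nu$ is not constant.
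\end{proof}

\begin{remark}
We recall why Theorem \ref{thm:quoted}(2) does not depend on the choice of numerical lattice. By Lemma \ref{lem:support}, which uses only Theorem \ref{thm:quoted}(1), the stable factors of $\cO_x$ have finite support. They have only scalar endomorphisms and no negative self-extensions, so they are shifted skyscraper sheaves. One of them maps nontrivially to $\cO_x$, so $\cO_x$ is stable.

The phases of the $\cO_x$ differ by even integers. After a small deformation making $Z$ rational, the heart is noetherian, and lying in it is an open condition in families \cite[Propositions 5.0.1 and 3.3.2]{AP}. As $X$ is connected, the phases agree.
\end{remark}

\begin{lemma}\label{lem:amplitude}
Let $M\in\cD^b(X)$.
\begin{enumerate}
\item If $M\in\cP((0,\infty))$, then $M\in\cD^{\le0}$.
\item If $M\in\cP(1)$, then $H^0(M)$ has finite length.
\item Let $M\in\cP((-\infty,0])$, and assume that its stable factors have supports of dimension at most $2$. Then $M\in\cD^{\ge0}$, and $H^0(M)$ has no nonzero subsheaf of dimension at most $1$.
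\end{enumerate}
\end{lemma}
\begin{proof}
If $H^m(M)$ is the top cohomology sheaf, then there is a nonzero map $M\to\cO_x[-m]$ for some $x$. This proves (1). It also shows that a stable object of phase $1$ is a skyscraper sheaf or lies in $\cD^{\le-1}$, which gives (2).

The conclusion of (3) is closed under extensions and holds for $\cO_x[-1]$. So let $M$ be stable and not of this form. Then $\Hom(\cO_x,M[j])=0$ for all $x$ and all $j\le1$. By Serre duality, $\Hom(M,\cO_x[k])=0$ for $k\ge n-1$. Hence $M$ is locally a bounded complex of free modules in degrees at least $2-n$.

Let $H^i(M)$ be the lowest cohomology sheaf. Let $y$ be one of its associated points, with closure of dimension $e\le2$. Over the regular local ring $\cO_{X,y}$ we have $\Ext^i(k(y),M_y)\ne0$, while $\Ext^*(k(y),\cO_{X,y})$ is concentrated in degree $n-e$. Therefore
\[
i\ge(2-n)+(n-e)=2-e .
\]
So $i\ge0$, and $i=0$ forces $e=2$.
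\end{proof}

\subsection{The tilt}
\begin{definition}
A smooth connected closed surface $W\subset X$ is \emph{contracted} if it is mapped to a point by a morphism from $X$ to an abelian variety, all of whose fibres have dimension at most $2$.
\end{definition}

We regard sheaves on $W$ as sheaves on $X$.

\begin{proposition}\label{prop:tilt}
Every coherent sheaf $G$ on a contracted surface $W$ fits into an exact sequence of sheaves
\[
0\to G'\to G\to G''\to0,\qquad G'\in\cP((0,1]),\quad G''\in\cP((-1,0]).
\]
If $G$ has dimension at most $1$, then $G''=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:support}, the stable factors of $G$ have supports of dimension at most $2$. By Lemma \ref{lem:amplitude}, an HN factor of phase greater than $1$ lies in $\cD^{\le-1}$, so it has no nonzero map to $G$. Likewise, an HN factor of phase at most $-1$ lies in $\cD^{\ge1}$, so it receives no nonzero map from $G$. Hence $G\in\cP((-1,1])$.

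Let $G'\to G\to G''$ be the truncation at phase $0$. Then $G'\in\cD^{\le0}$ and $G''\in\cD^{\ge0}$, and the long exact sequence shows that both are sheaves. The last claim follows from Lemma \ref{lem:amplitude}(3).
\end{proof}

\subsection{Inequalities for the central charge}
Let $W$ be a contracted surface with normal bundle $N$, and let $u$ be as in \eqref{eq:u}. Write
\[
u|_W\cdot\td(N)^{-1}=1+p+q[\mathrm{pt}],\qquad\eta=-\Im p\in\NS(W)_\RR .
\]
By Grothendieck-Riemann-Roch, a sheaf $G$ on $W$ has charge $Z(G)=-\int_W(1+p+q[\mathrm{pt}])\ch(G)$. In particular,
\begin{equation}\label{eq:im}
\Im Z(G)=\eta\cdot c_1(G)-\operatorname{rk}(G)\Im q .
\end{equation}
For $\xi\in\NS(W)_\RR$, put
\[
z_W(\xi)=-\int_Wu|_W\td(N)^{-1}e^\xi=-\tfrac12\xi^2-p\cdot\xi-q .
\]
Let $L_W\subset\NS(W)_\RR$ be the image of $\NS(\Alb X)_\RR$. It is a rational subspace. It contains an ample class, because the Albanese morphism is finite.

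\begin{proposition}\label{prop:ineq}
With this notation, the following statements hold.
\begin{enumerate}
\item We have $\eta\cdot C>0$ for every curve $C\subset W$. In particular, $\eta$ is nef.
\item If $\xi\in L_W$ is rational and $z_W(\xi)$ is real, then $z_W(\xi)>0$.
\item If $\xi\in L_W$ is arbitrary and $z_W(\xi)$ is real, then $z_W(\xi)\ge0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $\cO_C\in\cP((0,1])$ by Proposition \ref{prop:tilt}, and $\cO_C\notin\cP(1)$ by Lemma \ref{lem:amplitude}(2). So $\eta\cdot C=\Im Z(\cO_C)>0$.

(2) Lift $\xi$ to a rational class on $\bA=\Alb X$. Choose $m\geq1$ and a line bundle $L$ on $\bA$ of class $m^2\xi$. The pullback of $[m]_*L$ under the multiplication map $[m]$ is a direct sum of translates of $L$.

Let $G$ be the pullback of $[m]_*L$ to $W$. On some connected finite \'etale cover $\nu:W'\to W$, it becomes a sum of line bundles of numerical class $\nu^*\xi$. Hence $Z(G)=\operatorname{rk}(G)\,z_W(\xi)$.

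Take the sequence of Proposition \ref{prop:tilt}, and suppose that $G'$ has rank $r>0$. Then $\det\nu^*G'$ maps nontrivially to a summand of $\bigwedge^r\nu^*G$. So $\nu^*(r\xi-c_1(G'))$ is the class of an effective divisor, possibly zero. Since $\eta$ is nef and $\Im q=\eta\cdot\xi$, formula \eqref{eq:im} gives
\[
\Im Z(G')=\eta\cdot(c_1(G')-r\xi)\le0 .
\]
Thus $G'\in\cP(1)$, which contradicts Lemma \ref{lem:amplitude}(2). As $G$ is torsion-free on $W$, we conclude that $G'=0$ and $G\in\cP((-1,0])$. The charge of $G$ is real, and therefore positive.

(3) Approximate $Z$ by central charges $Z_k$ on the same lattice, with values in $\QQ+\ii\QQ$ and with $Z_k(\cO_x)=-1$. For large $k$ they lift to nearby stability conditions, which are normalized by Theorem \ref{thm:quoted}(2). Let $z_k$ be the associated polynomials.

Fix a rational ample class $\kappa\in L_W$ and rational classes $\xi_k\to\xi$ in $L_W$. The function $\Im z_k$ is affine with rational coefficients, and $\eta\cdot\kappa>0$ by (1). So there are rational numbers $x_k\to0$ with $\Im z_k(\xi_k+x_k\kappa)=0$. Apply (2) and pass to the limit.
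\end{proof}

Before turning to products, we record a first consequence.

\begin{corollary}\label{cor:BMT}
There is a smooth projective threefold $X$, with a rational class $\beta$ and a rational ample class $\omega$, such that $-\int_Xe^{-\beta-\ii\omega}\ch(-)$ is not the central charge of any numerical stability condition.
\end{corollary}
\begin{proof}
Let $\widetilde\bA$ be the blow-up of an abelian threefold $\bA$ at a point, with exceptional divisor $\PP^2$. Choose finite morphisms from $\widetilde\bA$ and from $\bA$ to $\PP^3$, and move one of them by a general projective transformation. By Kleiman's transversality theorem, $\widetilde\bA\times_{\PP^3}\bA$ and $\PP^2\times_{\PP^3}\bA$ are smooth.

Let $X$ be a component of the former, and let $W\subset X$ be a component of the latter. The second projection is finite, so the Albanese morphism of $X$ is finite. The map $X\to\widetilde\bA\to\bA$ shows that $W$ is contracted. Its normal bundle $N$ is the pullback of $\cO_{\PP^2}(-1)$, so $W^3>0$.

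We have $\td(N)^{-1}=e^{-W/2}(1+W^2/24)|_W$. For $\beta=-W/2$ this gives
\[
z_W(0)=\tfrac12\,\omega^2W-\tfrac1{24}W^3 .
\]
For small $\omega$ this is negative, contradicting Proposition \ref{prop:ineq}(2).
\end{proof}

\section{A surface without products}\label{sec:counter}
\subsection{Basic notions of Hirzebruch's surface}
Let $Y=\overline M_{0,5}$ be the del Pezzo surface of degree $5$. Its boundary $D\sim-2K_Y$ consists of ten lines, which meet in fifteen points. Following \cite{Hir}, let $\pi:\Sigma\to Y$ be the normalization of $Y$ in the Galois cover of $Y\setminus D$ with group
\[
\Gamma=H_1(Y\setminus D,\ZZ/5)\cong(\ZZ/5)^5 .
\]
The surface $\Sigma$ is smooth, and $\pi$ is ramified to order $5$ along $D$. So $K:=K_\Sigma\equiv-\frac35\pi^*K_Y$ is ample and $K^2=5625$. The Euler number is $5^5(2-\frac{10}5+\frac{15}{25})=1875$, and Noether's formula gives $\chi(\cO_\Sigma)=625$. Therefore
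\begin{equation}\label{eq:todd}
\td(\Sigma)^{-1}=e^{K/2}(1+s[\mathrm{pt}]),\qquad s=\tfrac18K^2-\chi(\cO_\Sigma)=\tfrac{625}8>0 .
\end{equation}

Let $F\to\PP^1=\overline M_{0,4}$ be the cover with group $H_1(M_{0,4},\ZZ/5)$, so that $F$ is the Fermat quintic curve. Each of the five forgetful maps $Y\to\overline M_{0,4}$ lifts to a map from $\pi^{-1}(Y\setminus D)$ to $F$. Since $\Sigma$ is normal and $F\to\PP^1$ is finite, the lift extends to a morphism $f_j:\Sigma\to F$. Let $C_j$ be a connected component of a general fibre of $f_j$. It is a smooth curve with trivial normal bundle.

\begin{lemma}\label{lem:surface}
The surface $\Sigma$ has the following properties.
\begin{enumerate}
\item Its Albanese morphism $a$ is finite, and $K\in a^*\NS(\Alb\Sigma)_\QQ$.
\item The restriction $H^1(\Sigma,\RR)\to H^1(C_1,\RR)\oplus H^1(C_2,\RR)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
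(1) View $Y$ as the blow-up of $\PP^2$ in four points, with the usual basis $l,e_1,\dots,e_4$ of $\NS(Y)$. The fibres of the forgetful maps have classes $l-e_j$ for $1\le j\le4$, and $2l-\sum e_j$. Their sum is $-2K_Y$. So the ample class $K$ is the pullback of a rational class under $\Sigma\to F^5\to\Jac(F)^5$. Both claims follow.

(2) Let $\bA'$ be the cokernel of $\Jac C_1\times\Jac C_2\to\Alb\Sigma$. The pullback to $\Sigma$ of an ample class on $\bA'$ is nef and orthogonal to $C_1+C_2$. For $j=1,2$, the curve $C_j$ is numerically a positive multiple of $\pi^*(l-e_j)$, so $(C_1+C_2)^2>0$. By the Hodge index theorem, the pullback is numerically trivial. Hence $\Sigma\to\bA'$ is constant and $\bA'=0$.
\end{proof}

Put $X=\Sigma\times\Sigma$, and write $K_1,K_2$ for the two pullbacks of $K$. The Albanese morphism of $X$ is finite. We use two families of contracted surfaces in $X$:
\begin{itemize}
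\item the products $W_{jk}=C_j\times C_k$ for $j,k\in\{1,2\}$, which are contracted by the map to $\Jac(F)^2$ induced by $f_j\times f_k$;
\item the graphs $W_g=\{(x,gx)\}$ for $g\in\Gamma$, which are contracted by $(x,y)\mapsto a(y)-a(gx)$.
\end{itemize}
The fibres of the second map have dimension at most $2$, because $a$ is finite.

\begin{theorem}\label{thm:main}
There is $t_0>0$ with the following property. For $0<t<t_0$, no numerical stability condition on $\cD^b(\Sigma\times\Sigma)$ has a central charge $Z$ with
\[
Z(A\boxtimes B)=Z_{\sigma_t}(A)\,Z_{\sigma_t}(B)\quad\text{for all }A,B\in\cD^b(\Sigma).
\]
In particular, $\sigma_t$ has no product with itself.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that such a stability condition exists for some $t>0$. We will bound $t$ from below. Since $Z(\cO_x)=1$, an odd shift normalizes the stability condition and changes the sign of $Z$. After this shift, write the class in \eqref{eq:u} as
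\[
u=e^{-\ii t(K_1+K_2)}(1+w_1+w_2+w_3+w_4),\qquad w_k\in N^k(X)_\CC .
\]
Let $\mathcal B\subset N^*(X)_\CC$ be the graded subring spanned by exterior products. Multiplication by $e^{-\ii t(K_1+K_2)}$ is a bijection of $\mathcal B$. So the hypothesis on $Z$ says that each $w_k$ is orthogonal to $\mathcal B$.

In particular, $w_1$ vanishes on all curves $C\times\mathrm{pt}$ and $\mathrm{pt}\times C$. Hence its real and imaginary parts lie in
\[
U=\NS(X)_\RR\cap\bigl(H^1(\Sigma,\RR)\otimes H^1(\Sigma,\RR)\bigr).
\]
All classes in $U$ are pulled back from $\NS(\Alb X)_\RR$, since $a^*$ is an isomorphism of Hodge structures on $H^1$.

\textbf{Step 1: the class $w_1$ is small.}
Let $W=W_{jk}$. Put $h=(K_1+K_2)|_W$, and write $w_1|_W=b+\ii b'$ with $b,b'$ real. The class $h$ is ample and orthogonal to $b$ and $b'$. All three classes lie in $L_W$.

The normal bundle of $W$ is trivial. Also $\int_Wu=-\frac12t^2h^2$, because $[W]\in\mathcal B$. Thus $\eta=th-b'$, and
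\[
\Im z_W(\xi)=\eta\cdot\xi,\qquad\Re z_W(\xi)=\tfrac12t^2h^2-\tfrac12\xi^2-b\cdot\xi .
\]
By Proposition \ref{prop:ineq}(1), $\eta$ is nef. Hence $\eta^2\ge0$, that is, $-b'^2\le t^2h^2$.

Next choose $x\in\RR$ such that $\xi=xh-b$ is orthogonal to $\eta$. Proposition \ref{prop:ineq}(3) gives
\[
0\le2z_W(\xi)=t^2h^2-x^2h^2+b^2,
\]
so $-b^2\le t^2h^2$ as well.

By the Hodge index theorem and Lemma \ref{lem:surface}(2), the quadratic form $v\mapsto-\sum_{j,k}(v|_{W_{jk}})^2$ is positive definite on $U$. We have just bounded its values on $\Re w_1$ and $\Im w_1$ by a fixed multiple of $t^2$. Consequently, there is a constant $M$, depending only on $\Sigma$, such that
\begin{equation}\label{eq:lambda}
\lambda_g:=\int_{W_g}K_1w_1\quad\text{satisfies}\quad|\lambda_g|\le Mt\quad\text{for all }g\in\Gamma .
\end{equation}

\textbf{Step 2: the class $w_2$ has mean zero on graphs.}
We have $\sum_g[W_g]=(\pi\times\pi)^*[\Delta_Y]$. Since $Y$ is a rational surface, the class of its diagonal $\Delta_Y$ is a combination of exterior products of algebraic classes. So this sum lies in $\mathcal B$. Putting $\mu_g=\int_{W_g}w_2$, we get $\sum_g\mu_g=0$. Fix $g\in\Gamma$ with $\Re\mu_g\ge0$.

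\textbf{Step 3: the inequality on this graph.}
Identify $W=W_g$ with $\Sigma$ by the first projection. Its normal bundle is $g^*T_\Sigma\cong T_\Sigma$, and both $K_1$ and $K_2$ restrict to $K\in L_W$. For $x\in\RR$, formula \eqref{eq:todd} gives
\begin{equation}\label{eq:graph}
-z_W\bigl((x-\tfrac12)K\bigr)=\tfrac12K^2(x-2\ii t)^2+\lambda_g(x-2\ii t)+\mu_g+s .
\end{equation}
The imaginary part is affine in $x$. It is not constant, because $\eta\cdot K>0$. Choose $x$ where it vanishes. By Proposition \ref{prop:ineq}(3),
\[
\tfrac12K^2x^2+x\Re\lambda_g-2K^2t^2+2t\Im\lambda_g+\Re\mu_g+s\le0 .
\]
The first two terms add up to at least $-|\lambda_g|^2/(2K^2)$. Using \eqref{eq:lambda} and $\Re\mu_g\ge0$, we obtain
\[
s\le\Bigl(2K^2+2M+\frac{M^2}{2K^2}\Bigr)t^2 .
\]
Since $s>0$, this is a positive lower bound for $t$, which completes the proof. \qed

\begin{remark}
For the most natural extension $u=e^{-\ii t(K_1+K_2)}$, the bound is explicit. Here $\lambda_g=\mu_g=0$. Formula \eqref{eq:graph} at $x=0$ and Proposition \ref{prop:ineq}(2) give $2K^2t^2>s=K^2/72$. So this central charge does not occur for any $t\le\frac1{12}$. We do not know whether this bound is sharp.
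\end{remark}

\end{document}
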